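\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\epsilon}
\newcommand{\cl}{\operatorname{cl}}

\title{Arborescent links and the Jones polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An \emph{arborescent link} is a link assembled from rational tangles by repeated addition and rotation. We prove that an arborescent link with the Jones polynomial of an unlink is an unlink. This follows from an inequality for the Jones polynomial near $t=-1$, which we derive from an indefinite Hermitian form on two-string tangles and a splicing formula. The same argument shows that a polynomial of determinant one is the Jones polynomial of only finitely many arborescent knots.

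More generally, the Jones polynomial detects the unknot among all knots whose double branched cover is a graph manifold. We also show that the unified Witten--Reshetikhin--Turaev invariant detects $S^3$ among the integral homology spheres which are graph manifolds.
\end{abstract}

\maketitle

\section{Introduction}

The Jones polynomial $V_L(t)$ \cite{Jones} is the simplest of the quantum link invariants, which come from functors on the category of tangles. Functoriality computes these invariants on any given link, but it does not describe the values they take on an infinite class of links. Habiro \cite{Habiro} singled out the determination of such ranges as a basic problem, and gave an algebraic method for it. The best known instance is the question of Jones \cite{Ten}: \emph{does the range of the Jones polynomial over the nontrivial knots contain $1$?}

The value $1$ is known not to occur for alternating and, more generally, semiadequate knots, for Montesinos knots and for closed $3$--braids (see Lickorish--Thistlethwaite \cite{LT} and Stoimenow \cite{Stoimenow}). The same holds for almost alternating knots (Lowrance--Spyropoulos \cite{LS}) and for knots with at most $24$ crossings (Tuzun--Sikora \cite{TS}). On the other hand, Eliahou, Kauffman and Thistlethwaite \cite{EKT} found nontrivial links with the Jones polynomial of an unlink. Eliahou and Fromentin \cite{EF} found, for each $r$, a nontrivial arborescent knot with $V\equiv1$ modulo $2^r$.

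In this paper we answer the question for all arborescent links, and for all knots whose double branched cover is a graph manifold. To our knowledge, neither case was known. We use three tools:
\begin{itemize}
\item an integer $\kappa(L)$, which measures the growth of $|V_L(t)|$ as $t$ leaves $-1$ along the unit circle,
\item an integer $n(T)$ attached to a two-string tangle $T$, which equals $1$ for rational tangles and becomes negative when such tangles are added,
\item a splicing formula for $\kappa$, whose correction term is expressed by $n$.
\end{itemize}

\subsection{Arborescent links}
Start from the two tangles with one crossing, and apply finitely many additions and quarter turns. The closure of the resulting tangle is called an \emph{algebraic} link by Conway \cite{Conway} and an \emph{arborescent} link by Bonahon and Siebenmann \cite{BS}. This class contains the two-bridge links, the Montesinos links, and the Kinoshita--Terasaka and Conway knots.

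\begin{Theorem}[Consequence of Theorem \ref{thm:main}]\label{T1}
If an arborescent link has the Jones polynomial of an unlink, then it is an unlink.
\end{Theorem}

\subsection{The Jones polynomial near $t=-1$}
Let $\tilde V_L$ be $V_L$ divided by the largest possible power of $t+1$. Define integers $d(L)>0$ and $\kappa(L)$ by
\[
|\tilde V_L(-e^{i\e})|^2=d(L)^2+\kappa(L)\e^2+O(\e^4).
\]
For a knot $K$, the number $d(K)$ is the determinant, and
\[
\kappa(K)=V_K'(-1)^2+V_K(-1)V_K'(-1)-V_K(-1)V_K''(-1).
\]
An unlink has $d=1$ and $\kappa=0$. So Theorem \ref{T1} follows from the next result, which restricts the range of the Jones polynomial by an inequality.

\begin{Theorem}[Part of Theorem \ref{thm:main}]\label{T2}
If $L$ is an arborescent link with $d(L)=1$, and $L$ is not an unlink, then $\kappa(L)>0$.
\end{Theorem}

For example, the pretzel knots $P(-2,3,5)$ and $P(-2,3,7)$ and the Kinoshita--Terasaka knot all have determinant $1$. Their values of $\kappa$ are $48$, $216$ and $2208$. In fact $\kappa$ bounds the complexity of such a knot.

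\begin{Theorem}[Theorem \ref{thm:finite}]\label{T3}
For each $C$, there are only finitely many arborescent knots $K$ with determinant $1$ and $\kappa(K)\le C$.
\end{Theorem}

\subsection{Graph manifolds}
By a \emph{graph manifold} we mean a compact orientable $3$--manifold each of whose prime summands is a union of Seifert fibered spaces along tori. The double branched cover of an arborescent knot is a graph manifold. So are the double branched covers of iterated torus knots and of their Whitehead doubles.

\begin{Theorem}[Theorem \ref{thm:graph}]\label{T4}
If the double branched cover of a nontrivial knot $K$ is a graph manifold, then $V_K\ne1$.
\end{Theorem}

There is a parallel result for Habiro's unified Witten--Reshetikhin--Turaev invariant $J_M$ \cite{Unified}. It is much easier, since the formulas it needs are already known.

\begin{Theorem}[Consequence of Theorem \ref{thm:wrt}]\label{T5}
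If an integral homology sphere $M\neq S^3$ is a graph manifold, then $J_M\neq1$.
\end{Theorem}

\subsection{Organization of the paper}
Section \ref{sec:prelim} fixes the notation for tangles and the Kauffman bracket. In Section \ref{sec:norm} we define $n(T)$ and prove the splicing formula. Section \ref{sec:third} treats the links to which that formula does not apply. Theorems \ref{T1}--\ref{T3} are proved in Section \ref{sec:arb}, Theorem \ref{T4} in Section \ref{sec:graph}, and Theorem \ref{T5} in Section \ref{sec:wrt}. We do not settle Jones's question for arbitrary knots, and Section \ref{sec:remarks} explains where the method stops.

\begin{remark}
Several ingredients have precedents. Mullins \cite{Mullins} related $V'(-1)$ to the Casson--Walker invariant. Eisermann \cite{Eisermann} studied the whole expansion at $t=-1$, and $d(L)$ is the modulus of his Jones determinant, up to normalization. The vector of a tangle used below extends the fraction of Conway \cite{Conway} and Krebes \cite{Krebes}. For rational tangles, our quotient $P/Q$ is the deformed rational number of Morier-Genoud and Ovsienko \cite{MGO}. The Hermitian form is Squier's form \cite{Squier} for the $3$--strand braid group. Our splicing formula has the same shape as that of Massuyeau and Moussard \cite{MM} for the degree $2$ part of the LMO invariant.

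One version of the preprint \cite{CC} announces that the Jones polynomial detects the unknot among all knots, while the title under which it is now listed claims only almost sure detection. We do not use it.
\end{remark}

\section{Tangles and the Kauffman bracket}\label{sec:prelim}

This section collects standard facts, in coordinates suited to $t=-1$. Links and tangles are unoriented, since orientations change $V_L$ only by a power of $t$.

\subsection{The invariants $d$ and $\kappa$}
Set $s=-t$ and $\Lambda=\Z[s,s^{-1}]$. A bar denotes the involution $s\mapsto s^{-1}$. Set
\[
D=(s-1)(\bar s-1).
\]
We regard the elements of $\Lambda$ as functions of a real variable $\e$ through $s=e^{i\e}$. The bar then becomes complex conjugation, and $D=\e^2-\e^4/12+O(\e^6)$.

After multiplication by $t^{1/2}$ if necessary, $V_L$ is a nonzero element of $\Lambda$. We write $F\doteq G$ if $F/G=\pm s^j(s-1)^k$ with $j,k\in\Z$. The numbers $d(L)$ and $\kappa(L)$ depend only on the class of $V_L$ under $\doteq$. If $\tilde V_L=\sum c_ks^k$, then
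\[
\kappa(L)=\Bigl(\sum kc_k\Bigr)^2-\Bigl(\sum c_k\Bigr)\Bigl(\sum k^2c_k\Bigr)\in\Z.
\]

\begin{definition}
A link $L$ is \emph{expanding} if $d(L)>1$, or if $d(L)=1$ and $\kappa(L)>0$.
\end{definition}

Under connected sum, $d$ is multiplicative and $\kappa/d^2$ is additive. Hence the property of being an unlink or expanding is preserved by connected sums.

\subsection{Tangles}
A \emph{tangle} is a compact $1$--manifold properly embedded in the $3$--ball with the four standard endpoints, considered up to isotopy fixing the boundary. Closed components are allowed. Let $T+T'$ be the horizontal sum, and let $T^*$ be $T$ turned by a right angle in the plane of the diagram. Let $\cl(T)$ be the link obtained by joining the two upper endpoints and the two lower endpoints of $T$. The tangle $[0]$ consists of two horizontal arcs, $[\infty]=[0]^*$, and $[\pm1]$ are the tangles with one crossing.

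The mapping class group of the four-punctured sphere acts on tangles. We call its elements \emph{changes of coordinates}. The group is generated by $T\mapsto T+[1]$, $T\mapsto T^*$ and the half turns about the three axes. Its quotient by the half turns is $PSL_2(\Z)$. The orbit of $[0]$ is the set of \emph{rational tangles}. These are classified by their fractions $p/q\in\mathbb Q\cup\{\infty\}$; see \cite{Conway,BS}.

\subsection{The bracket pair}
The Kauffman bracket \cite{Kauffman} of a tangle diagram has the form $\alpha\langle[0]\rangle+\beta\langle[\infty]\rangle$ with $\alpha,\beta\in\Z[A^{\pm1}]$. Here $t=A^{-4}$, and a circle has the value $\delta=-A^2-A^{-2}$.

Changing one smoothing in a state either changes the number of circles by one, or exchanges $[0]$ and $[\infty]$. Hence $\alpha=A^mQ$ and $\beta=A^{m-2}P$ for some $m\in\Z$ and $Q,P\in\Lambda$. The pair $u(T)=(Q,P)$ is an invariant of $T$ up to a factor $\pm s^j$, and the half turns do not change it. We have $u([0])=(1,0)$ and $u([\infty])=(0,1)$, and we choose the sign of $[1]$ so that $u([1])=(1,1)$.

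Since $\delta A^{-2}=s-1$ and $\delta A^2=\bar s-1$, we have
\begin{align}
u(T+T')&=\bigl(QQ',\ PQ'+QP'+(s-1)PP'\bigr),\label{eq:sum}\\
u(T^*)&=(P,-\bar sQ),\label{eq:rot}\\
V_{\cl(T)}&\doteq P+(\bar s-1)Q,\label{eq:cl}
\end{align}
where $u(T')=(Q',P')$. The last relation holds up to a unit, and it shows that $u(T)\ne0$. For any pair $(Q,P)$, set
\[
x=Q+(s-1)P,\qquad y=Q.
\]
Then \eqref{eq:sum} says that $x$ and $y$ are multiplicative under sums, and \eqref{eq:cl} becomes
\begin{equation}\label{eq:clxy}
V_{\cl(T)}\doteq x-(1-D)y.
\end{equation}

The \emph{reduced pair} of $T$ is $u(T)$ divided by the largest power of $s-1$ which divides both entries. \emph{From now on, $Q,P,x,y$ refer to the reduced pair.} The \emph{vector} of $T$ is
\[
(q,p)=(Q(1),P(1))\ne(0,0),
\]
which is defined up to sign.

Changes of coordinates act on pairs by invertible matrices over $\Lambda$, so they commute with reduction. The two generators act on vectors by $(q,p)\mapsto(q,p+q)$ and $(q,p)\mapsto(p,-q)$. In particular, the rational tangle with fraction $p/q$ in lowest terms has vector $(q,p)$.

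\section{The norm of a tangle}\label{sec:norm}

In this section we define $n(T)$, determine its sign on sums, and prove the splicing formula.

\subsection{Definition of $n(T)$}
Set
\begin{equation}\label{eq:N}
N(T)=\frac{x\bar x-(1-D)y\bar y}{D}
=Q\bar Q+P\bar P+\frac{P\bar Q}{\bar s-1}+\frac{\bar PQ}{s-1}.
\end{equation}
The element $x\bar x-y\bar y$ is bar-invariant and vanishes at $s=1$, so it is divisible by $D$. Thus $N(T)\in\Lambda$. Set
\[
n(T)=N(T)|_{s=1}\in\Z,\qquad \ell(T)=\frac{1-n(T)}2 .
\]

\begin{lemma}
Changes of coordinates preserve $N(T)$. In particular, $n(T)=1$ and $\ell(T)=0$ if $T$ is rational.
\end{lemma}

\begin{proof}
Adding $[1]$ replaces $(x,y)$ with $(sx,y)$, which preserves the first expression in \eqref{eq:N}. The substitution \eqref{eq:rot} exchanges the first two terms of the second expression, and also its last two terms. Finally, $N([0])=1$.
\end{proof}

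If $q=0$, then $x$ and $y$ are divisible by $s-1$. In this case, let $a,b\in\Z$ be the values of $x/(s-1)$ and $y/(s-1)$ at $s=1$. Then
\begin{equation}\label{eq:ab}
p=a-b,\qquad n(T)=a^2-b^2.
\end{equation}

\subsection{Negative tangles}
We call $T$ \emph{negative} if $n(T)<-1$, or equivalently if $\ell(T)>1$.

Let $T_1,T_2$ be tangles, and mark their invariants with subscripts. Suppose that $q_1$ and $q_2$ are not both $0$. Then \eqref{eq:sum}, applied to the reduced pairs, gives a reduced pair, with vector $(q_1q_2,\,p_1q_2+q_1p_2)$. By \eqref{eq:N},
\[
N(T_1+T_2)=N_1x_2\bar x_2+(1-D)y_1\bar y_1(N_2-y_2\bar y_2).
\]
Hence we have
\begin{align}
n(T_1+T_2)&=n_1q_2^2+n_2q_1^2-q_1^2q_2^2,\label{eq:nsum}\\
\ell(T_1+T_2)&=\ell_1q_2^2+\ell_2q_1^2+\tfrac12(q_1^2-1)(q_2^2-1).\label{eq:lsum}
\end{align}

\begin{lemma}\label{lem:neg}
Suppose that each of $T_1$ and $T_2$ is either negative, or rational with $|q_i|\ge2$. Then $T_1+T_2$ is negative.
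\end{lemma}

\begin{proof}
If both tangles are rational, then $\ell(T_1+T_2)\ge9/2$ by \eqref{eq:lsum}. If $T_1$ is negative and $q_2\ne0$, then $n_2\le q_2^2$, and \eqref{eq:nsum} gives $n(T_1+T_2)\le n_1$. The case with the indices exchanged is the same.

In the remaining case, both tangles are negative and $q_1=q_2=0$. By \eqref{eq:ab} we have $|a_i|<|b_i|$, so $a_1a_2\ne b_1b_2$. Therefore the reduced pair of $T_1+T_2$ has $x=x_1x_2/(s-1)$ and $y=y_1y_2/(s-1)$. It follows that
\[
n(T_1+T_2)=a_1^2a_2^2-b_1^2b_2^2\le(a_1^2-b_1^2)b_2^2\le n_1.\qedhere
\]
\end{proof}

\subsection{The splicing formula}

\begin{proposition}\label{prop:splice}
Let $T$ and $T'$ be tangles with vectors $(q,p)$ and $(q',p')$. Set $L=\cl(T+T')$ and $\Delta=pq'+qp'$.
\begin{enumerate}
\item If $\Delta\ne0$, then $d(L)=|\Delta|$.
\item If $\Delta=0$, and $T$ and $T'$ are negative, then $d(L)>1$.
\item Suppose $|\Delta|=1$. Let $R$ and $R'$ be the rational tangles with the same vectors as $T$ and $T'$. Then $L_1=\cl(T+R')$ and $L_2=\cl(R+T')$ have $d=1$, and
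\begin{equation}\label{eq:splice}
\kappa(L)=\kappa(L_1)+\kappa(L_2)+2\,\ell(T)\,\ell(T').
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:sum} and \eqref{eq:cl}, we have $V_L\doteq B(T,T')$, where
\[
B(T,T')=PQ'+QP'+(s-1)PP'+(\bar s-1)QQ'=\frac{xx'-(1-D)yy'}{s-1}.
\]
Its value at $s=1$ is $\Delta$. This proves (1), and also $d(L_1)=d(L_2)=1$ in (3).

Up to a unit, $B$ is unchanged by the two operations
\[
(T,T')\mapsto(T+[1],\,T'+[-1]),\qquad (T,T')\mapsto(T^*,T'^*).
\]
They preserve $n(T)$ and $n(T')$, and on either vector they generate the action of $SL_2(\Z)$. We use them to normalize the vectors.

(2) We may assume $q=0$. Then $q'=0$ as well, and $B/(s-1)$ has the value $aa'-bb'$ at $s=1$. By \eqref{eq:ab}, we have $|a|<|b|$, $|a'|<|b'|$ and $|b|,|b'|\ge2$. Hence
\[
d(L)=|aa'-bb'|\ge|b|+|b'|-1>1.
\]

(3) We first arrange $(q',p')=(0,1)$, so that $|q|=1$. By the first operation, we then arrange $(q,p)=(1,0)$. Now $R=[0]$ and $R'=[\infty]$, so
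\[
B(T,R')=Q+(s-1)P,\qquad B(R,T')=P'+(\bar s-1)Q'.
\]
Both have the value $1$ at $s=1$. Multiplying them, we obtain
\begin{equation}\label{eq:B}
B(T,T')=B(T,R')\,B(R,T')+(1-D)PQ'.
\end{equation}
Write $P=(s-1)P_0$ and $Q'=(s-1)Q_0$. By \eqref{eq:N}, we have $n(T)=1-2P_0(1)$ and $n(T')=1+2Q_0(1)$. Hence
\[
(1-D)PQ'=\ell(T)\ell(T')\e^2+O(\e^3).
\]
Taking squared moduli in \eqref{eq:B} gives \eqref{eq:splice}.
\end{proof}

\section{Expansions to third order}\label{sec:third}

The splicing formula will reduce the main theorem to two families of links. In this section we treat those families by direct estimates.

\subsection{Four additive invariants}
Let $T$ be a tangle with $q\ne0$. Then $x(1)=y(1)=q$. Define real numbers $f,g,h,\sigma$ by
\[
\log\frac xy=if\e-\frac g2\e^2+ih\e^3+O(\e^4),\qquad
\log\frac{|y|^2}{q^2}=-\sigma\e^2+O(\e^4).
\]
All four are additive under sums. For $[\pm1]$ we have $f=\pm1$ and $g=h=\sigma=0$. From $x/y=1+(s-1)P/Q$ and \eqref{eq:N}, we obtain
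\begin{equation}\label{eq:fg}
f=\frac pq,\qquad g=1-\frac{n(T)}{q^2}.
\end{equation}

\begin{lemma}\label{lem:exp}
For $c\in\{0,1\}$, the function $|x-(1-cD)y|^2/D$ is equal to
\[
p^2+\Bigl(q^2\bigl(\tfrac g2-c\bigr)^2+2pqh+p^2\bigl(\tfrac{1-f^2}{12}-\tfrac g2-c-\sigma\bigr)\Bigr)\e^2+O(\e^4).
\]
\end{lemma}

\begin{proof}
Write $x/y=re^{i\phi}$ and $r_0=1-cD$. Then
\[
r=1-\tfrac g2\e^2+O(\e^4),\quad r_0=1-c\e^2+O(\e^4),\quad \phi=f\e+h\e^3+O(\e^5).
\]
Hence we have
\begin{align*}
|x/y-r_0|^2&=(r-r_0)^2+4rr_0\sin^2(\phi/2)\\
&=f^2\e^2+\Bigl(\bigl(\tfrac g2-c\bigr)^2+2fh-\tfrac{f^4}{12}-f^2\bigl(\tfrac g2+c\bigr)\Bigr)\e^4+O(\e^6).
\end{align*}
It remains to multiply by $|y|^2/D=q^2\e^{-2}\bigl(1+(\tfrac1{12}-\sigma)\e^2+O(\e^4)\bigr)$.
\end{proof}

For $c=0$ the function in the lemma is $|P|^2$. For $c=1$ it describes the link $L=\cl(T)$, by \eqref{eq:clxy}. Thus $d(L)=|p|$ if $p\ne0$, and
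\begin{align}
d(L)&=|q|\,\bigl|\tfrac g2-1\bigr|&&\text{if $p=0$ and $g\neq2$},\label{eq:p0}\\
\kappa(L)&\ge q^2\bigl(\tfrac g2-1\bigr)^2-2|qh|-\sigma-\tfrac g2-1&&\text{if $|p|=1$}.\label{eq:p1}
\end{align}

\subsection{Rational tangles}

\begin{lemma}\label{lem:rat}
A rational tangle with $q\ge1$ satisfies
\[
g=1-q^{-2},\qquad |h|\le q/12,\qquad \sigma\le q^2/12.
\]
\end{lemma}

\begin{proof}
The first identity is \eqref{eq:fg}. We prove the inequalities by induction on $q$. If $q=1$, then the tangle is a sum of copies of $[\pm1]$, and $g=h=\sigma=0$.

Let $q\ge2$. After adding copies of $[\pm1]$, we may assume $0<|f|\le1/2$. Mark the invariants of $T^*$ with a star, so that $|q^*|=|p|$ and $f^*=-1/f$. Apply Lemma \ref{lem:exp} with $c=0$ to $T$ and to $T^*$. In view of \eqref{eq:rot}, this gives
\begin{align}
\sigma-\sigma^*&=\frac{g^2}{4f^2}+\frac{2h}f+\frac{1-f^2}{12}-\frac g2,\label{eq:r1}\\
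\sigma^*-\sigma&=\frac{g^{*2}f^2}4-2fh^*+\frac{1-f^{-2}}{12}-\frac{g^*}2.\label{eq:r2}
\end{align}
Adding these and multiplying by $12f^2$, we obtain
\[
24f(f^2h^*-h)=3g^2-1+(2-6g-6g^*)f^2+(3g^{*2}-1)f^4.
\]
We have $3/4\le g\le1$, $0\le g^*\le1$ and $f^2\le1/4$. So the right hand side is at most $2-\frac52f^2+2f^4\le2$, and at least $\frac{11}{16}-\frac{10}4-\frac1{16}>-2$. Together with \eqref{eq:r2}, this yields
\[
|h|\le\frac{|h^*|}4+\frac q{12|p|},\qquad
\sigma\le\sigma^*+|h^*|+\frac{q^2}{12p^2}+\frac{g^*}2.
\]
If $|p|=1$, then $g^*=h^*=\sigma^*=0$, and we are done. Otherwise $q\ge2|p|+1\ge5$, and the induction hypothesis gives
\[
|h|\le\frac{|p|}{48}+\frac q{24}\le\frac q{12},\qquad
\sigma\le\frac{p^2+|p|}{12}+\frac{q^2}{48}+\frac12\le\frac{q^2}{24}+\frac12\le\frac{q^2}{12}.\qedhere
\]
\end{proof}

\subsection{Sums of three rational tangles}

\begin{lemma}\label{lem:mont}
Let $R_1,R_2,R_3$ be rational tangles with $q_1,q_2,q_3\ge2$. Then the link $L=\cl(R_1+R_2+R_3)$ is expanding. If $d(L)=1$, then $\kappa(L)>(q_1q_2q_3)^2/40$.
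\end{lemma}

\begin{proof}
The sum $R_1+R_2+R_3$ has
\[
q=q_1q_2q_3,\qquad \frac pq=\sum_i\frac{p_i}{q_i},\qquad \frac g2-1=\frac12\Bigl(1-\sum_iq_i^{-2}\Bigr)\ge\frac18.
\]
If $|p|>1$, then $d(L)>1$. If $p=0$, then the $q_i$ are not all equal to $2$. Hence $q>8$, and $d(L)>1$ by \eqref{eq:p0}.

Let $|p|=1$. Then the $q_i$ are pairwise coprime, so in increasing order they are at least $2,3,5$. It follows that they are at most $q/15$, $q/10$, $q/6$, and that $q\ge30$. Using Lemma \ref{lem:rat}, we obtain
\begin{gather*}
\bigl(\tfrac g2-1\bigr)^2\ge\bigl(\tfrac{539}{1800}\bigr)^2>0.089,\qquad
2q|h|\le\tfrac1{18}q^2<0.056\,q^2,\\
\sigma\le\tfrac{19}{5400}q^2<0.004\,q^2,\qquad
\tfrac g2+1\le\tfrac52<0.003\,q^2.
\end{gather*}
Now \eqref{eq:p1} gives $\kappa(L)>0.026\,q^2$.
\end{proof}

\subsection{Knotted bands}
This subsection is needed only for Theorem \ref{T4}. For a knot $J$, define $v_2(J)$ and $v_3(J)$ by
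\[
V_J(e^w)=1-3v_2(J)w^2-6v_3(J)w^3+O(w^4).
\]
These are integers, and they are additive under connected sum. Together with the constants, they span the Vassiliev invariants of order at most $3$. The two trefoils have $(v_2,v_3)=(1,\pm1)$. We call $J$ \emph{admissible} if
\[
v_2(J)>0,\qquad |v_3(J)|\le v_2(J)^2.
\]
Let $W_J$ be the tangle obtained from $[0]$ by tying the two arcs, in parallel and with framing $0$, into the knot $J$.

\begin{lemma}\label{lem:band}
The tangle $W_J$ has vector $(1,0)$, and
\[
g=48v_2(J),\qquad |h|=144|v_3(J)|,\qquad \sigma=-48v_2(J).
\]
In particular, $\ell(W_J)=24v_2(J)$.
\end{lemma}

\begin{proof}
Use the blackboard parallel of a diagram of $J$ with writhe $0$, and take $m=0$ in the definition of the bracket pair. Then $x$ is the bracket of $\cl(W_J+[\infty])$. This is a diagram of the unknot with writhe $0$, so $x=1$.

The coefficient $y$ is the eigenvalue of $W_J$ on the second Jones--Wenzl idempotent. In other words, it is the colored Jones polynomial of $J$ for the $3$--dimensional representation, normalized to be $1$ for the unknot. This invariant is a specialization of the Kauffman polynomial (see Wenzl \cite{Wenzl}). The coefficient in its skein relation is $\pm(t-t^{-1})$, a curl contributes $t^{\pm2}$, and a circle contributes $t+1+t^{-1}$. At $t=-e^{i\e}$ we have $t-t^{-1}=O(\e)$ and $t^2=1+O(\e)$. By the argument of Birman and Lin \cite{BL}, the coefficient of $\e^k$ in $y$ is therefore a Vassiliev invariant of order at most $k$.

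For one of the trefoils, we have
\[
y=t^2+t^5-t^7+t^8-t^9-t^{10}+t^{11}=1+24\e^2+144i\e^3+O(\e^4),
\]
and the other has the conjugate value. Hence, for every $J$,
\[
y=1+24v_2(J)\e^2\pm144iv_3(J)\e^3+O(\e^4).
\]
The lemma follows from this and \eqref{eq:fg}.
\end{proof}

\begin{lemma}\label{lem:double}
If $J$ is admissible and $R$ is rational, then $L=\cl(W_J+R)$ is the unknot or is expanding.
\end{lemma}

\begin{proof}
Let $R$ have vector $(q,p)$ with $q\ge0$, and set $v=v_2(J)\ge1$. If $q=0$, then $L$ is the unknot. Otherwise $W_J+R$ has vector $(q,p)$, and Lemmas \ref{lem:rat} and \ref{lem:band} give
\[
48v\le g\le48v+1,\qquad |h|\le144v^2+\frac q{12},\qquad \sigma\le\frac{q^2}{12}-48v.
\]
If $|p|\ne1$, then $d(L)>1$, where we use \eqref{eq:p0} for $p=0$. If $|p|=1$, then \eqref{eq:p1} gives
\[
\kappa(L)\ge(23qv)^2-288qv^2-\frac{q^2}4+24v-\frac32>0.\qedhere
\]
\end{proof}

\section{Values of the Jones polynomial on arborescent links}\label{sec:arb}

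In this section we prove Theorems \ref{T1}--\ref{T3}. We allow admissible knotted bands along with rational tangles, in preparation for Section \ref{sec:graph}.

\subsection{Decompositions}
Let $Y$ be the pair obtained from $(S^3,\cl(T_1+T_2+T_3))$ by removing the interiors of the three balls which contain the $T_i$.

\begin{definition}
A \emph{decomposition} of a link $L$ is a nonempty finite family of disjoint spheres, each meeting $L$ transversely in four points, which cuts $(S^3,L)$ into pieces of the following homeomorphism types:
\begin{enumerate}
\item the pair $Y$, called a \emph{joint},
\item a rational tangle, called a \emph{leaf},
\item a tangle $W_J$ with $J$ admissible, called a \emph{band}.
\end{enumerate}
Its \emph{weight} is the number of leaves plus twice the number of bands.
\end{definition}

These three types are closed under mirror image, so we take all the homeomorphisms to preserve orientation. The pieces are the vertices of a tree. After a choice of coordinates, each sphere presents $L$ as $\cl(T+T')$, and each joint presents $L$ as $\cl(T_1+T_2+T_3)$. We call the tangles bounded by the spheres the \emph{branches}, and define their weights in the same way.

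Every arborescent link has a decomposition without bands. Indeed, each addition in its construction gives a joint, and the initial crossings and the closing arcs give the leaves.

A decomposition is \emph{reduced} if, at each joint, every $T_i$ which is a leaf has $|q_i|\ge2$.

\begin{lemma}\label{lem:reduce}
Suppose that $L$ has a decomposition of weight $m$ which is not reduced. Then either $L$ has a decomposition of weight less than $m$, or $L$ is a connected sum of two links which have such decompositions. In either case, no new bands are needed.
\end{lemma}

\begin{proof}
We may assume that, at some joint, $T_3$ is a leaf with $|q_3|\le1$. If $|q_3|=1$, then $T_3$ is a horizontal twist. The union of the joint and this leaf is then the product of a four-punctured sphere and an interval. So we can discard two of the three spheres, which lowers the weight by one.

If $q_3=0$, then $T_3=[\infty]$, and $L$ is a connected sum of $\cl(T_1+[\infty])$ and $\cl(T_2+[\infty])$. Let $m_i\ge1$ be the weight of $T_i$. These two links have decompositions of weights $m_1+1$ and $m_2+1$, while $m=m_1+m_2+1$.
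\end{proof}

\begin{lemma}\label{lem:branch}
In a reduced decomposition, each branch which is not a leaf is negative.
\end{lemma}

\begin{proof}
A band is negative by Lemma \ref{lem:band}. Any other such branch is, up to a change of coordinates, the sum of the two smaller branches at a joint. So the assertion follows by induction from Lemma \ref{lem:neg}.
\end{proof}

\subsection{The inequality}

\begin{theorem}\label{thm:main}
A link which has a decomposition is an unlink or is expanding.
\end{theorem}

\begin{proof}
We use induction on the weight $m$. By Lemma \ref{lem:reduce}, we may assume that the decomposition of the link $L$ is reduced.

\textbf{Case 1.} Every sphere bounds a leaf. Then the pieces are two leaves, or a band and a leaf, or a joint and three leaves. In the first situation, $L=\cl(R)$ for a rational tangle $R$ with some vector $(q,p)$. This is an unlink if $|p|\le1$, and otherwise $d(L)=|p|>1$. The other two situations are covered by Lemmas \ref{lem:double} and \ref{lem:mont}.

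\textbf{Case 2.} Some sphere bounds no leaf. Write $L=\cl(T+T')$ along this sphere. Both $T$ and $T'$ have weight at least $2$, and they are negative by Lemma \ref{lem:branch}. If $|\Delta|\ne1$, then $d(L)>1$ by Proposition \ref{prop:splice}.

Let $|\Delta|=1$. The links $L_1$ and $L_2$ of that proposition are obtained by replacing $T'$ or $T$ with a single leaf. Hence they have decompositions of weight less than $m$. Since $d(L_1)=d(L_2)=1$, the induction hypothesis gives $\kappa(L_1),\kappa(L_2)\ge0$. By \eqref{eq:splice}, we have
\[
\kappa(L)\ge2\ell(T)\ell(T')>0.\qedhere
\]
\end{proof}

\subsection{Finiteness}

\begin{theorem}\label{thm:finite}
For each $C$, there are only finitely many arborescent knots $K$ with $d(K)=1$ and $\kappa(K)\le C$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:reduce}, $K$ is a connected sum of knots which have reduced decompositions without bands. Each nontrivial summand contributes at least $1$ to $\kappa(K)$. So we may assume that $K$ itself has such a decomposition, with at least one joint.

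Since $V_K(-1)=\pm1$, at each joint we have
\begin{equation}\label{eq:det}
p_1q_2q_3+q_1p_2q_3+q_1q_2p_3=\pm1.
\end{equation}
Thus the $q_i$ are pairwise coprime. In particular, if one of them is $0$, then the other two are $\pm1$. So the last term in \eqref{eq:lsum} is never negative.

For a branch $T$, let $\hat T$ be obtained from $K$ by replacing the opposite branch with the rational tangle of the same vector. By \eqref{eq:splice} and Theorem \ref{thm:main}, we have $0\le\kappa(\hat T)\le\kappa(K)$.

At a joint, let $R_i$ be the rational tangle with the vector of $T_i$, and set $T=T_1+T_2$. Then $\hat T=\cl(T_1+T_2+R_3)$. Apply \eqref{eq:splice} first along $T_1$ and then along $T_2$, and drop a nonnegative term. This gives
\begin{equation}\label{eq:super}
\kappa(\hat T)\ge\kappa(\hat T_1)+\kappa(\hat T_2)+\kappa(\cl(R_1+R_2+R_3))+2\ell_1\,\ell(T_2+R_3).
\end{equation}
The same holds with the indices $1$ and $2$ exchanged.

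\textbf{Step 1.} \emph{The number of leaves is bounded.} We claim that a branch $T=T_1+T_2$ contains at most $\kappa(\hat T)+\ell(T)$ leaves. This follows by induction from \eqref{eq:lsum} and \eqref{eq:super}. Up to exchanging the indices, there are four cases.
\begin{itemize}
\item If $T_1$ and $T_2$ are leaves, then $\ell(T)\ge2$.
\item If only $T_2$ is a leaf, then $\ell(T)\ge4\ell_1\ge\ell_1+1$.
\item If neither is a leaf and $q_1q_2\ne0$, then $\ell(T)\ge\ell_1+\ell_2$.
\item If neither is a leaf and $q_2=0$, then $\ell(T)=\ell(T_2+R_3)=\ell_2$, and the last term of \eqref{eq:super} is at least $\ell_1$.
\end{itemize}
If $K$ has at least four leaves, then $K=\cl(T+T')$ with $T$ and $T'$ negative. Since $\ell(T)+\ell(T')\le2\ell(T)\ell(T')$, the claim and \eqref{eq:splice} show that $K$ has at most $\kappa(K)$ leaves.

\textbf{Step 2.} \emph{The $q_i$ are bounded at each joint.} If all $|q_i|\ge2$, this follows from \eqref{eq:super} and Lemma \ref{lem:mont}. Otherwise we may assume $|q_3|\le1$. Then $T_3$ is negative, and \eqref{eq:splice} gives $\ell(T_1+T_2)\le\kappa(K)$. If $|q_1|\ge2$, then either $|q_2|\ge2$, or $|q_2|=1$ and $\ell_2>1$. In both cases \eqref{eq:lsum} gives $q_1^2\le\ell(T_1+T_2)$. The same argument bounds $q_2$.

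\textbf{Step 3.} \emph{There are finitely many gluings.} Moving horizontal twists among $T_1,T_2,T_3$ changes only the identification of the joint with $Y$. It replaces $p_i$ with $p_i+k_iq_i$, where $k_1+k_2+k_3=0$. By Step 2 and \eqref{eq:det}, we may thus assume that the three vectors at each joint lie in a fixed finite set. These vectors determine the leaves.

Now consider a sphere between two joints. Changes of coordinates act on vectors as they act on slopes, so each of the two branches bounded by the sphere determines a slope on it. The two slopes are distinct by \eqref{eq:det}. In the coordinates of either joint, they lie in a fixed finite set. A mapping class of the four-punctured sphere is determined up to finite ambiguity by the images of two distinct slopes. Hence there are finitely many possible gluing maps. By Step 1, there are also finitely many possible trees.
\end{proof}

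\section{Knots whose double branched covers are graph manifolds}\label{sec:graph}

In this section we deduce Theorem \ref{T4} from Theorem \ref{thm:main}.

\subsection{Graph knots}
A \emph{graph knot} is a knot obtained from the unknot by cabling and connected sums. By Soma \cite{Soma} and Gordon \cite{Gordon}, these are exactly the knots whose exteriors have simplicial volume $0$.

\begin{lemma}\label{lem:graphknot}
Every nontrivial graph knot is admissible.
\end{lemma}

\begin{proof}
Connected sums preserve admissibility. Let $J$ be admissible or trivial, and set $v=v_2(J)$. Let $J'$ be the $(r,k)$--cable of $J$, where $r\ge2$ is the winding number and $k$ is prime to $r$. Set $e=(r^2-1)(k^2-1)/24$. Then we have
\[
v_2(J')=r^2v+e,\qquad v_3(J')=r^2v_3(J)+\frac{rk}6\bigl((r^2-1)v+e\bigr).
\]
These identities come from expanding the cabling formula (see Morton \cite{Morton})
\[
\{2\}V_{J'}=t^{rk/2}\bigl(t^{-k/2}\{r+1\}J_{r+1}-t^{k/2}\{r-1\}J_{r-1}\bigr).
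\]
Here $\{j\}=t^{j/2}-t^{-j/2}$, and $J_j$ is the normalized $j$--dimensional colored Jones polynomial of $J$, which satisfies
\[
J_j(e^w)=1-(j^2-1)\bigl(vw^2+2v_3(J)w^3\bigr)+O(w^4).
\]

We see that $v_2(J')>0$ unless $J'$ is trivial. If $|k|\ge2$, then
\[
(r-r^{-1})(|k|-|k|^{-1})\ge\tfrac32\cdot\tfrac83=4,
\]
so $r|k|/6\le e$. Hence $r|k|e/6\le e^2$ for all $k$. Since $|k|/6\le1+(k^2-1)/12$ and $v\le v^2$, we also have
\[
\frac{r|k|}6(r^2-1)v\le r^2(r^2-1)v^2+2r^2ve.
\]
Adding these two bounds to $r^2|v_3(J)|\le r^2v^2$ gives $|v_3(J')|\le(r^2v+e)^2$.
\end{proof}

\subsection{The covering involution}

\begin{proposition}\label{prop:inv}
Let $K$ be a prime knot whose double branched cover $M$ is both a graph manifold and an integral homology sphere. Then $K$ is a graph knot or has a decomposition.
\end{proposition}

\begin{proof}
The manifold $M$ is irreducible (see Kim--Tollefson \cite{KT}). If $M$ is Seifert fibered, then the orbifold theorem implies that $K$ is a torus knot or a Montesinos knot; see \cite{BP,Dunbar}. So we assume that $M$ has a nonempty family of JSJ tori.

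Since $M$ is a homology sphere, the dual graph of this family is a tree. Each piece has a unique Seifert fibration, with planar base and with exceptional fibers of pairwise coprime orders; see Eisenbud--Neumann \cite{EN}. Let $\iota$ be the covering involution, and let $\tilde K$ be its fixed circle. By Meeks and Scott \cite{MS}, we may assume that $\iota$ preserves the family of tori and the fibrations of the pieces.

If the exterior of $\tilde K$ is a graph manifold, then the exterior of $K$ has simplicial volume $0$, and $K$ is a graph knot. This happens in the following two situations.
\begin{itemize}
\item The involution exchanges the two sides of a JSJ torus. Then $\tilde K$ is an essential curve on that torus.
\item The involution preserves a piece which meets $\tilde K$, and preserves the orientation of its fibers. Then $\tilde K$ is a fiber.
\end{itemize}
Assume that neither situation occurs. Then each piece which meets $\tilde K$ is invariant, and $\iota$ reverses its fibers and acts on its base as a reflection. An invariant boundary torus of such a piece meets $\tilde K$ in four points. The invariant pieces form a subtree, so all of them meet $\tilde K$. Their exceptional fibers are invariant, because the orders within one piece are distinct.

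Cut the base of each invariant piece along invariant circles crossing the mirror. After discarding parallel tori, we obtain regions of three kinds:
\begin{enumerate}
\item a pair of pants with three invariant boundary circles,
\item a disc with at most one cone point,
\item a disc with two holes, which the reflection exchanges.
\end{enumerate}
The invariant tori project to spheres which meet $K$ in four points. Over regions of the first two kinds, the quotients by $\iota$ are a joint and a rational tangle; see Montesinos \cite{Montesinos} and \cite{BS}.

Over a region of the third kind, the quotient is the tangle $[0]$ with a neighborhood of a ring around the two arcs removed. Behind the two holes lie two unions of JSJ pieces, which $\iota$ exchanges. They project homeomorphically onto one graph manifold $X\subset S^3\setminus K$, whose boundary is an incompressible torus.

The union of $X$ and the ball with the ring removed is a ball in $S^3$. The ball with the ring removed is a once-punctured solid torus, and the two arcs run parallel to its core. Hence $X$ is the exterior of this core $J$, and the union is $W_J$ up to horizontal twists. Since $J$ is a nontrivial graph knot, it is admissible by Lemma \ref{lem:graphknot}. So the spheres form a decomposition of $K$.
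\end{proof}

\begin{theorem}\label{thm:graph}
If the double branched cover of a knot $K$ is a graph manifold and $V_K=1$, then $K$ is the unknot.
\end{theorem}

\begin{proof}
Suppose that $K$ has a prime summand $K'$. Then $V_{K'}$ is a unit. The Jones polynomial of any knot satisfies $V(1)=1$ and $V'(1)=0$, so $V_{K'}=1$. The double branched cover of $K'$ is a summand of that of $K$, and hence a graph manifold. It is a homology sphere, since $d(K')=1$. By Proposition \ref{prop:inv}, Lemma \ref{lem:graphknot} and Theorem \ref{thm:main}, we have $v_2(K')>0$ or $\kappa(K')>0$. Either inequality contradicts $V_{K'}=1$.
\end{proof}

\section{The unified invariant of graph homology spheres}\label{sec:wrt}

In this section we apply the same induction to $3$--manifolds. For an integral homology sphere $M$, the Taylor expansion of $J_M$ at $1$ is the Ohtsuki series $\tau_M$ \cite{Unified}. Let $\mu(M)$ be the coefficient of $w^2$ in $\log\tau_M(e^w)$. It is additive under connected sum and independent of the orientation.

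\subsection{Two formulas for $\mu$}
Let $M=\Sigma(a_1,\dots,a_r)$ be a Seifert homology sphere with $r\ge3$ exceptional fibers. Set $a=a_1\cdots a_r$ and $G(z)=(\sinh z)^{2-r}\prod_i\sinh(z/a_i)$. By Lawrence and Rozansky \cite{LR}, there are constants $c_0,c_1$ such that
\[
\tau_M(e^w)=\frac{c_0e^{c_1w}}{\sinh(w/2)}\sum_{k\ge0}\frac{G^{(2k)}(0)}{k!}\Bigl(\pm\frac{aw}4\Bigr)^k,
\]
where the sign depends on the orientation. Set $S_j=\sum_ia_i^{-j}-(r-2)$. Then $\log(aG(z)/z^2)=S_2z^2/6-S_4z^4/180+O(z^6)$, and hence
\begin{equation}\label{eq:seifert}
\mu(M)=\frac{a^2(S_2^2-S_4)-2}{48}.
\end{equation}
This is positive, since $a\ge30$ and $S_4<-1/2$.

Next, let a torus split a homology sphere $M$ into homology solid tori $X$ and $X'$. Let $M_1$ (resp.\ $M_2$) be obtained from $M$ by replacing $X'$ (resp.\ $X$) with a solid torus which has the same null-homologous slope. Set $v_2(X)=\frac12\Delta_X''(1)$, where $\Delta_X$ is the symmetric Alexander polynomial with $\Delta_X(1)=1$.

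By Ohtsuki \cite{Ohtsuki}, $\mu$ is a fixed multiple of the connected degree $2$ part of the LMO invariant. The splicing formula of Massuyeau and Moussard \cite{MM} for that part therefore gives
\begin{equation}\label{eq:MM}
\mu(M)=\mu(M_1)+\mu(M_2)+c\,v_2(X)v_2(X')
\end{equation}
with a universal constant $c$. To find $c$, split $\Sigma(2,3,5,7)$ so that $M_1=\Sigma(2,3,35)$ and $M_2=\Sigma(5,7,6)$. Then $v_2(X)=1$ and $v_2(X')=48$. By \eqref{eq:seifert}, we obtain $4056=1224+1680+48c$. Thus $c=24$.

\subsection{Positivity of $\mu$}

\begin{theorem}\label{thm:wrt}
If an integral homology sphere $M\ne S^3$ is a graph manifold, then $\mu(M)>0$.
\end{theorem}

\begin{proof}
By additivity, it suffices to treat irreducible $M$. We use induction on the number of JSJ pieces. The Seifert case is \eqref{eq:seifert}.

Otherwise, split $M$ along a JSJ torus. The prime summands of $M_1$ and $M_2$ are graph manifolds with fewer JSJ pieces than $M$, so $\mu(M_1),\mu(M_2)\ge0$. By \eqref{eq:MM}, it remains to show that $v_2(X)>0$ whenever $X$ is one side of a JSJ torus. We show by induction on the number of pieces in $X$ that $\Delta_X$ has positive degree and that its roots lie on the unit circle. Then $\Delta_X$ is a nonempty product of factors $1+(t-2+t^{-1})/|1-\zeta|^2$, and so $v_2(X)>0$.

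In the piece adjacent to $\partial X$, the exceptional fibers and the other boundary tori give homology solid tori $X_1,\dots,X_r\subset X$ with $r\ge2$. Let $q_i\ge0$ be the class of a regular fiber in $H_1(X_i)\cong\Z$. The $q_i$ are pairwise coprime, and $q_i\ge2$ if $X_i$ is a solid torus. We use the splicing formula for Alexander polynomials \cite{EN}. If some $q_i$ is $0$, it gives $\Delta_X=\Delta_{X_i}$, and the induction hypothesis applies. Otherwise, with $q=q_1\cdots q_r$, it gives up to a unit
\[
\frac{\Delta_X(t)}{t-1}=(t^q-1)^{r-1}\prod_i\frac{\Delta_{X_i}(t^{q/q_i})}{t^{q/q_i}-1}.
\]
Hence all the roots lie on the unit circle. Moreover, $(\deg\Delta_{X_i}-1)/q_i\ge-1/2$ for each $i$. So $\deg\Delta_X-1\ge q(r/2-1)\ge0$.
\end{proof}

\section{Remarks}\label{sec:remarks}

\subsection{Other polynomials}
The Jones polynomial is a specialization of both the HOMFLYPT polynomial and the Kauffman polynomial. So Theorems \ref{T1} and \ref{T4} hold for these invariants too.

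\subsection{Arbitrary links}
Theorem \ref{T2} does not extend to all knots. For any knots $J$ and $J'$, the knot $K=\cl(W_J+W_{J'}^*)$ has determinant $1$. The two links $L_1,L_2$ in Proposition \ref{prop:splice} are then unknots, so Lemma \ref{lem:band} gives
\[
\kappa(K)=1152\,v_2(J)\,v_2(J').
\]
This is negative if $J$ is a trefoil and $J'$ is the figure-eight knot, and it is $0$ if $v_2(J')=0$. Thus, once the double branched cover has a hyperbolic piece, $\kappa$ has no fixed sign, and our argument gives no information on Jones's question. For links, the examples of \cite{EKT} show that Theorem \ref{T1} fails without the hypothesis of arborescence.

\subsection{Other determinants}
We do not know whether the Jones polynomial is finite-to-one on the set of all arborescent knots. The proof of Theorem \ref{T3} uses determinant $1$ in an essential way, through \eqref{eq:splice}.

\end{document}
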